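\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{knowntheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ah}{\widehat A}
\newcommand{\kh}{\widehat\kappa}
\newcommand{\heat}{\mathord{\Box}}
\newcommand{\step}[1]{\smallskip\noindent\emph{\textbf{#1}}}
\title[Logarithmic convexity estimates]{Sharp Logarithmic Convexity Estimates for Mean Curvature Flow}
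\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local convexity and cylindrical estimates for properly immersed mean curvature flows under an intermediate convexity condition alone. No pointwise or integral curvature bound, area bound or noncollapsing condition is required. The estimates are of Hamilton--Ivey type: $\kappa_1\ge-CH/\log(2+\rho H)$, where $\rho$ is the parabolic distance to the boundary. The logarithmic rate is optimal. For uniformly $(n-1)$-convex flows, and for closed embedded mean convex flows, we also find the optimal asymptotic constant, which is $1/2$ in every dimension. As an application, every spacetime-proper ancient flow with $|A|\le LH$ is weakly convex.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and objectives}
Much of the singularity analysis of mean convex mean curvature flow rests on the fact that the second fundamental form improves where the curvature is large. For closed hypersurfaces this is expressed by the umbilic estimate of Huisken \cite{Huisken84} and by the convexity and cylindrical estimates of Huisken--Sinestrari \cite{HS99,HS09}. White \cite{White03} gave another proof of convexity for embedded flows.

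The known local versions of these estimates all have a further hypothesis. Haslhofer--Kleiner \cite{HK17} assume noncollapsing. Langford \cite{Langford23} assumes pointwise and integral bounds for $H$ near the parabolic boundary. Cheng \cite{Cheng26} recently removed the pointwise bound and kept the integral one. Moreover, these results have the form $\kappa_1\ge-\varepsilon H-C_\varepsilon$ with no explicit dependence on $\varepsilon$. This contrasts with the Hamilton--Ivey estimate for three-dimensional Ricci flow \cite{Hamilton95,Ivey93}, which gives a logarithmic rate.

In this paper we remove the additional hypotheses and determine the optimal rate. For large classes of flows we also determine the optimal constant in front of that rate. To our knowledge, the logarithmic bound is new even for closed embedded surfaces in $\R^3$.

\subsection{Local estimates with a logarithmic rate}
Let $X:M^n\times I\to\R^{n+1}$, $n\ge2$, be a smooth mean curvature flow, where $M$ has no boundary. Our conventions are $\partial_tX=-H\nu$ and $A=D\nu$, and the principal curvatures are $\kappa_1\le\dots\le\kappa_n$. The flow is \emph{properly defined} in a spacetime region if every compact subset of the region has compact preimage under $(X,t)$. We identify a region with its preimage. For $m\in\{0,\dots,n-1\}$ and $\alpha>0$ we consider the condition
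\begin{equation}\label{eq:cone}
 \kappa_1+\dots+\kappa_{m+1}\ge\alpha|A|.
\end{equation}
The closest earlier result is the following.

\begin{knowntheorem}[Cheng {\cite[Theorem~1.1]{Cheng26}}]
Let $\lambda>\delta>0$, $q>0$ and $T=R^2/(2n)$. Consider a flow properly defined in $\overline{B_{\lambda R}}\times[0,T)$ that satisfies \eqref{eq:cone} on the parabolic boundary and has
\[
 \mathcal E_q=R^{q-n-2}\Big(T\int_{M_0\cap B_{\lambda R}}H^q+\delta^{-2}\int_0^T\!\!\int_{M_t\cap(B_{\lambda R}\setminus B_{(\lambda-\delta)R})}H^q\Big)<\infty .
\]
For $\varepsilon>0$, $\vartheta\in(0,1)$ and $\tau\in(0,\frac1{2n})$, both $-\kappa_1$ and $(n-m)\kappa_n-H$ are at most
\[
 \varepsilon H+c(n,\alpha,q,\varepsilon)\,D\Big[1+(D^{n+2-q}\mathcal E_q)^{\frac2{q(n+2)}}\Big]R^{-1}
\]
on $B_{(\lambda-\delta)\vartheta R}\times[\tau R^2,T)$, where $D=1+\tau^{-1/2}+((1-\vartheta)(\lambda-\delta))^{-1}$.
\end{knowntheorem}

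Our main result needs only the pinching condition. On $B_R\times(0,T)$ let
\[
 \rho=\min\{R-|X|,\sqrt t\}
\]
be the parabolic distance to the boundary.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $m\in\{0,\dots,n-1\}$ and $\alpha,R,T>0$. Consider a smooth mean curvature flow, properly defined in $\overline{B_R}\times[0,T)$, for which \eqref{eq:cone} holds on $(\overline{B_R}\times\{0\})\cup(\partial B_R\times(0,T))$. Then
\begin{align}
 \kappa_1&\ge-\frac{CH}{\log(2+\rho H)},\label{eq:convexity}\\
 (n-m)\kappa_n-H&\le\frac{CH}{\log(2+\rho H)}\label{eq:cylindrical}
\end{align}
on $B_R\times(0,T)$, where $C=C(n,\alpha)$. If $m=0$, then also
\begin{equation}\label{eq:umbilic}
 n\kappa_n-H\le CH(1+\rho H)^{-\sigma_0},\qquad \sigma_0=\sigma_0(n,\alpha)>0 .
\end{equation}
\end{theorem}

In the customary form, the estimates read as follows.

\begin{corollary}\label{cor:eps}
In the setting of Theorem~\ref{thm:main}, for every $\varepsilon\in(0,1]$,
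\[
 \max\{-\kappa_1,\ (n-m)\kappa_n-H\}\le\varepsilon H+e^{C(n,\alpha)/\varepsilon}\rho^{-1}.
\]
\end{corollary}

On the region in Cheng's theorem the parabolic distance to the boundary is at least $R/D$. His conclusion therefore holds with the error term $e^{C/\varepsilon}DR^{-1}$, whatever the size of $\mathcal E_q$. Letting the region exhaust spacetime gives the next result.

\begin{theorem}\label{thm:ancient}
Let $X:M^n\times(-\infty,0)\to\R^{n+1}$ be a smooth ancient mean curvature flow such that $(X,t)$ is proper and \eqref{eq:cone} holds everywhere. Then
\[
 \kappa_1\ge0,\qquad (n-m)\kappa_n\le H,\qquad |A|^2\le\frac{H^2}{n-m}.
\]
In particular, a spacetime-proper ancient flow with $|A|\le LH$ for some $L>0$ is weakly convex.
\end{theorem}

\begin{remark}
Lee--Naff--Zhu \cite[Theorem~1.3]{LNZ25} proved the last assertion for flows with finite entropy and polynomial curvature growth. Cheng \cite[Theorem~1.3]{Cheng26} proved Theorem~\ref{thm:ancient} for flows with uniform Euclidean area growth. The condition $|A|\le LH$ cannot be weakened to $H>0$, by the examples of Mramor--Payne \cite{MP21}.
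\end{remark}

\subsection{The optimal constants}
A closed embedded mean convex hypersurface is \emph{$\alpha$-noncollapsed} if it has interior and exterior tangent balls of radius $\alpha/H$ at every point. Andrews \cite{Andrews12} showed that the flow preserves this condition.

\begin{theorem}\label{thm:sharp}
In the setting of Theorem~\ref{thm:main}, assume that either
\begin{enumerate}
\item[(a)] $m\le n-2$, or
\item[(b)] the hypersurfaces are closed, embedded and $\alpha$-noncollapsed.
\end{enumerate}
For every $\varepsilon>0$ there is $K=K(n,\alpha,\varepsilon)$ such that, wherever $\rho H\ge K$,
\begin{equation}\label{eq:sharp}
 \kappa_1\ge-\Big(\frac12+\varepsilon\Big)\frac{H}{\log(\rho H)},\qquad
 (n-m)\kappa_n-H\le\Big(\frac m2+\varepsilon\Big)\frac{H}{\log(\rho H)}.
\end{equation}
\end{theorem}

In particular, \eqref{eq:sharp} holds with $\rho=\sqrt t$ and some $K$ for the flow of any closed embedded hypersurface with $\kappa_1+\dots+\kappa_{m+1}>0$. Neither constant can be lowered.

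\begin{proposition}\label{prop:example}
Let $1\le m\le n-1$ and $\varepsilon>0$. There are a closed embedded flow on $[0,T)$ with $\kappa_1+\dots+\kappa_{m+1}>0$, and a point $p$, such that $H(p,t)\to\infty$ as $t\to T$ and
\[
 (n-m)\kappa_n-H=-m\kappa_1\ge m\Big(\frac12-\varepsilon\Big)\frac H{\log H}
\]
at $(p,t)$ for all $t$ near $T$.
\end{proposition}

This is the behavior predicted by the normal form of a nondegenerate cylindrical singularity; see Sun--Xue \cite{SX22}. We give a direct proof. The example shows that the rate in \eqref{eq:convexity}--\eqref{eq:cylindrical} is optimal for every $m\ge1$. One case remains open: for $m=n-1$ without (b), we obtain the optimal rate but do not determine the optimal constant.

Section~\ref{sec:prelim} develops the tools, which concern Brownian motion along the flow. Theorem~\ref{thm:main} and Corollary~\ref{cor:eps} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:ancient} in Section~\ref{sec:ancient}. Section~\ref{sec:sharp} contains the proofs of Theorem~\ref{thm:sharp} and Proposition~\ref{prop:example}.

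\section{Preliminaries}\label{sec:prelim}

Write $\heat=\nabla_t-\Delta$, where $\nabla_t$ is the time derivative compatible with the evolving metric $g$. The standard evolution equations are
\begin{equation}\label{eq:evol}
 \heat X=0,\qquad \heat\nu=|A|^2\nu,\qquad \heat A=|A|^2A .
\end{equation}
Since $\partial_tg=-2HA$ and $\operatorname{Ric}=HA-A^2$, the Bochner formula gives
\begin{equation}\label{eq:bochner}
 \heat\nabla f=A^2\nabla f\qquad\text{whenever }\heat f=0 .
\end{equation}

We use Brownian motion for a time-dependent metric, as constructed in \cite{ACT08} and \cite[Section~3]{HN18}. It was applied to mean curvature flow in \cite{Coulibaly11}. Let $\beta=(\beta^1,\beta^\perp)$ be Brownian motion in $\R\times\R^{n-1}$, normalized by $d[\beta^a,\beta^b]=2\delta_{ab}\,ds$. Fix a point $(p,t_0)$ and an orthonormal frame there. The construction gives a path $(x_s,t_0-s)$ and a parallel orthonormal frame $E_a(s)$ along it, both adapted to $\beta$. The components of any smooth tensor $S$ in this frame satisfy
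\begin{equation}\label{eq:ito}
 dS=\nabla_aS\,d\beta^a-\heat S\,ds .
\end{equation}
Repeated indices are summed unless a range is indicated. We always stop the path inside a compact set, so that the local martingales below are martingales.

By \eqref{eq:evol} and \eqref{eq:ito},
\begin{equation}\label{eq:mart}
 e^{\int_0^s|A|^2}A_{ab}\quad\text{is a martingale.}
\end{equation}
Regard $E_a$ as a vector in $\R^{n+1}$. Applying \eqref{eq:bochner} to the coordinate functions, we get
\begin{equation}\label{eq:frame}
\begin{gathered}
 dX=E_a\,d\beta^a,\qquad d\nu=A_{ab}E_b\,d\beta^a-|A|^2\nu\,ds,\\
 dE_b=-A_{ab}\,\nu\,d\beta^a-A_{bc}A_{cd}E_d\,ds .
\end{gathered}
\end{equation}
Let $e_a=E_a(0)$. For a number $\varkappa\ne0$ define
\[
 y=\frac{\langle e_1,\nu\rangle}{\varkappa},\qquad
 \eta_b=\frac{\langle e_1,E_b\rangle-\delta_{1b}}{\varkappa},\qquad
 \xi_a=\frac{A_{a1}}{\varkappa}.
\]
Then $y(0)=0$, $\eta(0)=0$, and \eqref{eq:frame} gives the linear system
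\begin{equation}\label{eq:linear}
 dy=w_a\,d\beta^a-|A|^2y\,ds,\qquad
 d\eta_b=-yA_{ab}\,d\beta^a-A_{ab}w_a\,ds,\qquad w=\xi+A\eta .
\end{equation}

We first recall that pinching propagates from the boundary.

\begin{lemma}\label{lem:cone}
In the setting of Theorem~\ref{thm:main}, condition \eqref{eq:cone} holds on all of $\overline{B_R}\times[0,T)$. Hence, with $L=1/\alpha$,
\begin{equation}\label{eq:L}
 |A|\le LH,\qquad \kappa_{m+1}\ge\alpha n^{-3/2}H .
\end{equation}
\end{lemma}

\begin{proof}
The symmetric matrices satisfying \eqref{eq:cone} form a closed convex cone. Stop the martingale \eqref{eq:mart} at the parabolic boundary and take its expectation. For \eqref{eq:L}, note that $\kappa_{m+1}\ge\alpha|A|/n\ge0$ and $H\le\sqrt n|A|$.
\end{proof}

The next lemma is a Bernstein-type estimate. Its point is that the bound involves the curvature only at the point where the gradient is evaluated.

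\begin{lemma}[Gradient estimate]\label{lem:gradient}
Consider a flow properly defined in $\overline{B_R}\times[t_0,t_1]$ with $|A|\le LH$ there. Let $f$ be a smooth solution of $\heat f=0$ on this region with $|f|\le1$. For $\epsilon\in\{0,1\}$ put
\[
 \psi=\frac R{R^2-|X|^2}+(t-t_0+\epsilon)^{-1/2}.
\]
Let $K\ge K_0(n,L)$. If $\epsilon=1$, assume that $|\nabla f|\le(K-1)(H+\psi)$ at time $t_0$. Then $|\nabla f|\le K(H+\psi)$.
\end{lemma}

\begin{proof}
Since $\heat|X|^2=-2n$, we have $|\nabla\psi|\le2\psi^2$ and $|\heat\psi|\le C\psi^3$, with $C=C(n)$. Thus
\[
 \heat(\psi f^2)=f^2\heat\psi-2\psi|\nabla f|^2-4f\langle\nabla\psi,\nabla f\rangle\le-\psi|\nabla f|^2+C\psi^3 .
\]
By \eqref{eq:bochner}, $\heat|\nabla f|\le|A|^2|\nabla f|$ where $\nabla f\neq0$. Let $P=|\nabla f|+\psi f^2-K(H+\psi)$. Where $P>0$ we have $|\nabla f|\ge(K-1)(H+\psi)$, and therefore
\[
 \heat P-|A|^2P\le\psi\big[-(K-1)^2(H+\psi)^2+C(1+K)\psi^2+KL^2H^2\big]<0
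\]
if $K_0$ is large. Also $P\le0$ near the lateral boundary, and at time $t_0$ (near it if $\epsilon=0$). Since $|A|$ is bounded on the compact region, the maximum principle gives $P\le0$.
\end{proof}

By a \emph{normalized sequence} we mean flows $X_j$ with base points $(p_j,0)$ such that:
\begin{itemize}
\item at the base point, $X_j=0$ and the frame $(\nu,E_1,\dots,E_n)$ is a fixed basis $(e_0,\dots,e_n)$;
\item $X_j$ is properly defined in $\overline{B_{R_j}}\times[-R_j^2,0]$ and satisfies $|A|\le LH$ there, where $R_j\to\infty$.
\end{itemize}
We drive all their Brownian paths by the same $\beta$, and often omit the index $j$.

The following proposition replaces the area bounds of earlier arguments. It says that, in a direction in which the hypersurface is flat, the endpoint of the path remembers only the total displacement. The proof is an integration by parts in the manner of Bismut \cite{Bismut84}.

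\begin{proposition}\label{prop:endpoint}
Fix $\tau,\bar H>0$ and a normalized sequence. Let $\sigma_j\le\tau$ be stopping times up to which $|X|\le R_j/2$ and $H\le\bar H$. Suppose that the events $\Omega_j=\{\sigma_j=\tau\}$ have probability tending to one, and that
\[
 \sup_{s\le\sigma_j}\big|(A_{ab}(s))-\operatorname{diag}(\bar\kappa_1(s),\dots,\bar\kappa_n(s))\big|\to0
\]
in probability, where the $\bar\kappa_a$ are deterministic and continuous and $\bar\kappa_1\equiv0$. If $F_j:M_j\to\R$ are Borel functions and $F_j(x_\tau)1_{\Omega_j}$ converges weakly in $L^2$ to $F$, then $F$ is measurable with respect to the $\sigma$-field $\cG$ generated by $\beta^1_\tau$ and $\beta^\perp|_{[0,\tau]}$.
\end{proposition}

\begin{proof}
Truncating $F_j$ at height $K$ changes the weak limit by $O(1/K)$ in $L^1$. After truncation and approximation we may thus assume that $F_j$ is smooth and $|F_j|\le1$.

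By Gronwall's inequality, $(X,\nu,E_a)$ converges uniformly in probability to the solution $(\bar X,\bar\nu,\bar E_a)$ of \eqref{eq:frame} with $A=\operatorname{diag}(\bar\kappa_a)$. Here $\bar E_1=e_1$ and $\bar X=\beta^1e_1+\bar X^\perp$, where $\bar X^\perp\perp e_1$ is a functional of $\beta^\perp$. Substituting $d\beta^a=\langle\bar E_a,d\bar X^\perp\rangle$ for $a\ge2$ turns the equations for the frame into a system driven by $\bar X^\perp$. Hence $\bar X^\perp$ and $\beta^\perp$ generate the same $\sigma$-field.

Fix $0=s_0<\dots<s_N=\tau$ and $\omega_1,\dots,\omega_N\in\R^{n+1}$, and let $\Psi=\exp(i\sum_l\langle\omega_l,\bar X_{s_l}\rangle)$. Let $k$ be continuous, affine on each $[s_{l-1},s_l]$, with $k(0)=k(\tau)=0$, and put $I=\int_0^\tau\dot k\,d\beta^1$. We claim that
\begin{equation}\label{eq:ibp}
 \E[F\Psi I]=2i\sum_lk(s_l)\langle\omega_l,e_1\rangle\,\E[F\Psi].
\end{equation}

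Choose a compact smooth domain in $M_j$ whose interior contains the projection of the preimage of $\overline{B_{R_j}}\times[-\tau,0]$. Put $f_{N+1}=F_j$. For $l=N,\dots,1$, let $f_l$ solve $\heat f_l=0$ on this domain for $t\in[-s_l,-s_{l-1}]$, with zero Dirichlet data and initial value $e^{i\langle\omega_l,X\rangle}f_{l+1}$. Then $|f_l|\le1$. Apply Lemma~\ref{lem:gradient} to real and imaginary parts, with $\epsilon=0$ for $f_N$ and with $\epsilon=1$ for $f_{N-1},\dots,f_1$ in turn. Along the stopped path this gives
\begin{equation}\label{eq:gradpath}
 |\nabla f_l|\le C(\tau-s)^{-1/2},
\end{equation}
with $C$ independent of $j$. For $s\in[s_{l-1},s_l]$ set
\[
 \Phi_s=f_l\prod_{r<l}e^{i\langle\omega_r,X_{s_r}\rangle},\qquad
 D_a(s)=\nabla_af_l\prod_{r<l}e^{i\langle\omega_r,X_{s_r}\rangle}.
\]
Up to time $\sigma_j$, the process $\Phi$ is a bounded continuous martingale with $d\Phi=D_a\,d\beta^a$, and $\Phi_{\sigma_j}$ converges weakly to $F\Psi$. With $m_j(s)=\E[D_1(s);s<\sigma_j]$, It\^o's isometry gives
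\begin{equation}\label{eq:isometry}
 \E[\Phi_{\sigma_j}I]=2\int_0^\tau\dot k\,m_j\,ds .
\end{equation}

By \eqref{eq:bochner}, the drift of $D_1$ on each interval is $-A_{1b}A_{bc}D_c$. It tends to zero because $\bar\kappa_1=0$. By \eqref{eq:gradpath} and $\Pb(\Omega_j)\to1$, a subsequence of $m_j$ therefore converges on each $(s_{l-1},s_l)$ to a constant $m^l$. For $l<N$ we have $D_1(s_l-)-D_1(s_l+)=i\langle\omega_l,E_1\rangle\Phi_{s_l}$, and so
\[
 m^l-m^{l+1}=i\langle\omega_l,e_1\rangle\E[F\Psi].
\]
Dominated convergence in \eqref{eq:isometry} and summation by parts give \eqref{eq:ibp}.

Now take $\Psi=e^{i\vartheta I}\Psi_0$, where $\vartheta\in\R$ and $\Psi_0=\exp(ic\beta^1_\tau+i\sum_l\langle\omega'_l,\bar X^\perp_{s_l}\rangle)$. For this choice the sum in \eqref{eq:ibp} equals $\vartheta\int\dot k^2$. Hence $\chi(\vartheta)=\E[F\Psi]$ solves $\chi'=-2\vartheta(\int\dot k^2)\chi$, and
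\[
 \E[Fe^{iI}\Psi_0]=e^{-\int\dot k^2}\E[F\Psi_0]=\E[e^{iI}]\,\E[F\Psi_0].
\]
Since $I$ is independent of $\cG$, the same identity holds for $\E[F\mid\cG]$ in place of $F$. The functions $e^{iI}\Psi_0$ span a dense subspace of $L^2$ of $\beta|_{[0,\tau]}$. Thus $F=\E[F\mid\cG]$.
\end{proof}

It follows that the endpoint cannot determine the L\'evy-type areas
\[
 \cA^b=\int_0^1\beta^1\,d\beta^b,\qquad b=2,\dots,n .
\]

\begin{corollary}\label{cor:levy}
Assume the hypotheses of Proposition~\ref{prop:endpoint} on the flows, with $\tau=1$. Let $z_j:M_j\to\R$ and $\zeta_j:M_j\to\R^{n-1}$ be Borel. Suppose that the $\zeta_j$ are uniformly bounded and that $\Pb(|\zeta_j(x_1)|\ge c_0)\to1$ for some $c_0>0$. Then $z_j(x_1)-\zeta_j(x_1)\cdot\cA$ does not tend to zero in probability.
\end{corollary}

\begin{proof}
Otherwise a subsequence of $(z_j(x_1),\zeta_j(x_1),\beta,\cA)$ converges in law to $(z,\zeta,\beta,\cA)$, with $z=\zeta\cdot\cA$ and $\zeta\ne0$. For bounded continuous $\chi$, the variable $\E[\chi(z,\zeta)\mid\beta]$ is the weak limit of $\chi(z_j,\zeta_j)(x_1)1_{\Omega_j}$, so it is $\cG$-measurable. The bridge $\mathring\beta_s=\beta^1_s-s\beta^1_1$ is independent of $\cG$. It is therefore independent of $(z,\zeta,\beta^1_1,\beta^\perp)$.

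Condition on the latter variables. Integrating by parts, $\zeta\cdot\cA$ is a constant minus $\int_0^1\zeta\cdot\beta^\perp\,d\mathring\beta$. This is a Gaussian variable. Its variance is positive, since almost surely the path of $\beta^\perp$ spans $\R^{n-1}$ and so $\zeta\cdot\beta^\perp$ is not constant. But $z$ is conditionally constant, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:eps}}\label{sec:main}

We first describe the argument. As in \cite{White03,HK17}, we rescale at a point where the estimate fails in an extremal way. Having no curvature bound nearby, we do not take a limit of the flows, and instead follow a Brownian path backward in time. Extremality gives the identity \eqref{eq:identity}. It shows that $A$ is almost parallel along the path and that the parallel transport of the extremal direction stays close to an eigenspace of $A$. Eigenspaces depend only on the endpoint, whereas parallel transport differs from a function of the endpoint by curvature times the areas $\cA^b$. This contradicts Corollary~\ref{cor:levy}. Holonomy thus takes the place of Simons' identity in the Huisken--Sinestrari argument.

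Where $H>0$, write $\Ah=A/H$ and $\kh_i=\kappa_i/H$. Where $H=0$ we have $A=0$ and there is nothing to prove. For the convexity and cylindrical estimates take, respectively,
\[
 U=-\Ah\qquad\text{and}\qquad U=\Ah-\frac g{n-m}.
\]
Let $u\le L$ be the largest eigenvalue of $U$. For $\gamma>0$ let $\varphi(u)=-\gamma/u$. In the proof of \eqref{eq:umbilic}, where $u<1$, we take $\varphi(u)=\gamma\log u$ instead. In both cases $\varphi<0$. For $\Lambda\ge1$ define
\begin{equation}\label{eq:Q}
 Q=\log(\rho H)+\Lambda|\Ah|^2+\varphi(u)\qquad\text{on }\{\rho H>0,\ u>0\}.
\end{equation}
Call $(p,t_0)$ a \emph{maximum point} if $Q\le Q(p,t_0)$ at all times $t\le t_0$. By properness, the sets $\{Q\ge c,\ t\le t_1\}$ are compact for $t_1<T$. So if $Q>c$ somewhere, there is a maximum point with $Q>c$.

Denote values at a maximum point by a subscript $0$. Start the Brownian path there, in an eigenframe with $U_{11}=u_0$. Write $\Ah_0=\operatorname{diag}(\ell_1,\dots,\ell_n)$ in this frame, and set
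\begin{equation}\label{eq:notation}
\begin{gathered}
 \mu=u_0,\qquad \theta=\frac1{\varphi'(\mu)},\qquad \delta=\frac\theta\mu,\qquad
 Y=\log\frac{\rho H}{\rho_0H_0}+\Lambda\big(|\Ah|^2-|\Ah_0|^2\big),\\
 W=\mu(1-\delta Y+2\delta^2Y^2)\,g-U,\qquad Z_s=\frac H{H_0}e^{\int_0^s|A|^2}.
\end{gathered}
\end{equation}
Thus $\delta=\mu/\gamma$ for the first choice of $\varphi$, and $\delta=1/\gamma$ for the second.

\begin{lemma}\label{lem:identity}
At times $t\le t_0$ we have $W\ge0$ wherever $\delta|Y|\le1/2$. If $\rho H$ is bounded below by a positive constant up to a stopping time $\sigma$, then, with all processes evaluated at $\sigma$,
\begin{equation}\label{eq:identity}
 \frac1\theta\E[ZW_{11}]+\E[Z\log Z]+\Lambda\,\E\big[Z|\Ah-\Ah_0|^2\big]
 =\E\Big[Z\Big(\int_0^\sigma|A|^2ds-\log\frac\rho{\rho_0}+2\delta Y^2\Big)\Big].
\end{equation}
Moreover $\E[Z\log Z]\ge0$.
\end{lemma}

\begin{proof}
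Where $u>0$, maximality gives $\varphi(u)\le\varphi(\mu)-Y$. This says $u\le\mu/(1+\delta Y)$ or $u\le\mu e^{-\delta Y}$, according to the choice of $\varphi$. For $\delta|Y|\le1/2$, both bounds are at most the positive number $\mu(1-\delta Y+2\delta^2Y^2)$. Hence $W\ge0$.

By \eqref{eq:mart}, $Z$ and $Z\Ah_{ab}$ are martingales. Consequently
\[
 \E Z=1,\qquad\E[ZU_{11}]=\mu,\qquad \E[Z(|\Ah|^2-|\Ah_0|^2)]=\E[Z|\Ah-\Ah_0|^2].
\]
The first two identities give $\theta^{-1}\E[ZW_{11}]+\E[ZY]=2\delta\E[ZY^2]$. Inserting the third and $\log(H/H_0)=\log Z-\int_0^\sigma|A|^2$ gives \eqref{eq:identity}. The last assertion is Jensen's inequality.
\end{proof}

We call a point at a time $t\le t_0$ \emph{comparable} if $H/H_0$ and $\rho/\rho_0$ lie in $[\frac12,2]$ there.

\begin{proposition}\label{prop:key}
Fix $n,m,\alpha$ and let $\Lambda=1$. There is no sequence of flows as in Theorem~\ref{thm:main}, with parameters $\gamma_j$ and maximum points, such that $\rho_0H_0\to\infty$, $\delta\to0$ and the following holds. There are $c_0>0$ and $\omega_j\in(0,1]$ with
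\begin{equation}\label{eq:gap}
 \frac{\theta}{\ell_1^2\,\omega_j}\to0,
\end{equation}
such that at every comparable point $\Ah$ has a unit eigenvector $v$ with $\Ah(v,v)\ge c_0$ and $W(v,v)\ge\omega_j$.
\end{proposition}

\begin{proof}
Suppose that there is such a sequence, and put $h=(\theta/(\ell_1^2\omega_j))^{1/8}\to0$. Translate, rotate and rescale so that the maximum point is the base point and $H_0=h$. Then $\rho_0\to\infty$. We obtain a normalized sequence with $R_j=\sqrt{\rho_0}$, and $\rho/\rho_0\to1$ uniformly on $\overline{B_{R_j}}\times[-R_j^2,0]$. Let $\sigma$ be the first time at which $s=1$, or $|X|=R_j/2$, or $H\notin(h/2,2h)$.

\step{The curvature is almost parallel.}
For large $j$ and $s\le\sigma$ we have $|Y|\le C$, $\frac12\le Z\le3$ and $0\le W\le Cg$. The right side of \eqref{eq:identity} tends to zero, uniformly over all stopping times bounded by $\sigma$. Since $Z\log Z-Z+1\ge(Z-1)^2/6$, it follows that $Z_\sigma-1$ and $Z_\sigma\Ah_\sigma-\Ah_0$ tend to zero in $L^2$. Doob's inequality gives
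\begin{equation}\label{eq:parallel}
 \sup_{s\le\sigma}\big(|H/h-1|+|A/h-\Ah_0|\big)\to0\quad\text{in }L^2 .
\end{equation}
As $\E|X_\sigma|^2\le2n$, we conclude that $\Pb(\sigma=1)\to1$. Thus the hypotheses of Proposition~\ref{prop:endpoint} hold with $\bar\kappa_a=0$.

For large $j$, the identity \eqref{eq:identity} also gives
\begin{equation}\label{eq:W11}
 \E[W_{11}(s\wedge\sigma)]\le\theta\qquad(0\le s\le1).
\end{equation}
Now $W=\pm(\Ah-\ell_1g)+O(\theta)$, and $|WE_1|^2\le CW_{11}$ because $0\le W\le Cg$. Since $\theta=o(\ell_1^2)$, it follows from \eqref{eq:parallel} and \eqref{eq:W11} that
\begin{equation}\label{eq:column}
 \frac{A_{a1}(s\wedge\sigma)}{\ell_1h}\to\delta_{a1}\quad\text{in $L^2$, uniformly in $s$.}
\end{equation}

\step{The holonomy.}
Consider \eqref{eq:linear} with $\varkappa=\ell_1h$, stopped at $\sigma$. By \eqref{eq:column} and Gronwall's inequality, $y$ and $\eta$ are bounded in $L^2$, uniformly in $s$. Since $|A|\le Ch$, the second equation gives $\eta=O(h)$ in $L^2$. Hence $w_a\to\delta_{a1}$, and the first equation gives $y\to\beta^1$. Returning to the second equation and using \eqref{eq:parallel}, we find
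\begin{equation}\label{eq:holonomy}
 h^{-1}\eta_b(1)+\ell_b\cA^b\to0\quad\text{in probability, for }b\ge2 .
\end{equation}

\step{The contradiction.}
At time $-1$, make a Borel choice of $v$ at the comparable points, and put $v=0$ elsewhere. On $\{\sigma=1\}$ let $v_b=\langle v(x_1),E_b(1)\rangle$. As $v$ is an eigenvector of $W\ge0$, we have $W_{11}\ge\omega_jv_1^2$. So \eqref{eq:W11} gives
\[
 \E[v_1^2;\sigma=1]\le\theta/\omega_j=\ell_1^2h^8 .
\]
In particular $v_1$ and $v_1/(\ell_1h^2)$ tend to zero in probability. By the definition of $\eta$,
\[
 \langle e_1,v\rangle=v_1+\ell_1h\,\eta_bv_b .
\]
Also $E_b(1)\to e_b$ in probability by \eqref{eq:frame}. Define functions on $M_j$ by
\[
 z_j=-\frac{\langle e_1,v\rangle}{\ell_1h^2},\qquad \zeta_j=\big(\ell_b\langle v,e_b\rangle\big)_{b\ge2}.
\]
By \eqref{eq:holonomy}, $z_j(x_1)-\zeta_j(x_1)\cdot\cA\to0$ in probability. By \eqref{eq:parallel} and $v_1\to0$, the difference $|\zeta_j(x_1)|-|\Ah v|$ tends to zero in probability, and $|\Ah v|\ge c_0$. This contradicts Corollary~\ref{cor:levy}.
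\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Lambda=1$. In each case we show that there is $\gamma=\gamma(n,\alpha)$ such that $Q\le\gamma$ on all flows. If not, then for each $j$ there is a flow with a maximum point at which $Q>j$, for the parameter $\gamma=j$. Since $\varphi<0$ and $|\Ah|\le L$, we have $\rho_0H_0\to\infty$. Also $\delta\to0$. It remains to find $v$ and $\omega_j$ as in Proposition~\ref{prop:key}.

\step{The convexity estimate.}
Here $\ell_1=-\mu$ and $\theta/\ell_1^2=1/j$. Let $v$ be an eigenvector for $\kh_n\ge1/n$. Then $W(v,v)\ge1/n$, and \eqref{eq:gap} holds with $\omega_j=1/n$. This contradiction shows that
\[
 \gamma/u\ge\log(\rho H)-\gamma\qquad\text{wherever }u>0 .
\]
So $u\le2\gamma/\log(\rho H)$ if $\log(\rho H)\ge2\gamma$. Together with $u\le L$, this proves \eqref{eq:convexity}.

\step{The cylindrical estimate.}
By \eqref{eq:convexity}, there is $\gamma'>0$ such that $-\kh_1\le\gamma'/\log(\rho H)$ wherever $\rho H$ is large. Since $Q\to\infty$ at the maximum points, $\log(\rho H)\ge\gamma/\mu$ at all comparable points for large $j$. Hence $-\kh_1\le\gamma'\mu/\gamma$ there.

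Let $v$ be an eigenvector for $\kh_{m+1}$, which is bounded below by \eqref{eq:L}. Since $(n-m)\kh_{m+1}\le1-m\kh_1$, we get
\begin{equation}\label{eq:cylgap}
 W(v,v)\ge\mu\Big(1-\frac{m\gamma'}{(n-m)\gamma}-o(1)\Big).
\end{equation}
We may thus take $\omega_j=c\mu$ with a fixed small $c>0$. As $\ell_1\ge1/n$, the quotient in \eqref{eq:gap} is $O(\delta)$. Proposition~\ref{prop:key} gives a contradiction, and \eqref{eq:cylindrical} follows as before.

\step{The case $m=0$.}
Take $\varphi(u)=\gamma\log u$. Since $\kh_1\le1/n$, the same $v$ satisfies $W(v,v)\ge\mu(1-o(1))$, and again the quotient in \eqref{eq:gap} is $O(\delta)$. Hence $Q\le\gamma$ for some $\gamma$, which gives $u\le e(\rho H)^{-1/\gamma}$. Together with $u<1$, this proves \eqref{eq:umbilic}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eps}]
If $\log(2+\rho H)\ge C/\varepsilon$, both quantities are at most $\varepsilon H$. Otherwise $H\le e^{C/\varepsilon}/\rho$, and both are at most $CH/\log2$. Enlarging $C$ gives the claim.
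\end{proof}

\section{Applications to ancient flows}\label{sec:ancient}

\begin{proof}[Proof of Theorem~\ref{thm:ancient}]
Fix $(p,t_0)$. Apply Corollary~\ref{cor:eps} in $\overline{B_R(X(p,t_0))}\times[t_0-R^2,0)$, where $\rho(p,t_0)=R$. Let $R\to\infty$ and then $\varepsilon\to0$. This gives $\kappa_1\ge0$ and $(n-m)\kappa_n\le H$, and hence $|A|^2\le\kappa_nH\le H^2/(n-m)$. The condition $|A|\le LH$ is \eqref{eq:cone} with $m=n-1$ and $\alpha=1/L$.
\end{proof}

Theorem~\ref{thm:ancient} applies to the flow generated by a properly immersed translator. Such a translator is therefore weakly convex as soon as $|A|\le LH$, in every dimension.

\section{The optimal constants}\label{sec:sharp}

The proof of Theorem~\ref{thm:sharp} uses \eqref{eq:identity} over a long time interval, with a large weight $\Lambda$. This forces the curvature along the path to behave as on a shrinking cylinder. Proposition~\ref{prop:endpoint} then gives a precise lower bound for $W_{11}$.

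In case (b) we need two known results.
\begin{itemize}
\item Consider $\alpha$-noncollapsed flows defined on backward parabolic balls of radii tending to infinity, with $H\le1$ at the centers. A subsequence converges smoothly on compact subsets of $\R^{n+1}\times(-\infty,0]$ to an $\alpha$-noncollapsed flow of convex sets \cite[Theorem~1.12]{HK17}.
\item Every convex ancient curve shortening flow is a line, a shrinking circle, a grim reaper or an Angenent oval \cite{BLT20}. The last two are not $\alpha$-noncollapsed for any $\alpha$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $U=-\Ah$ and fix $\gamma>1/2$. We claim that $\log(\rho H)-\gamma/u$ is bounded above, uniformly over all flows satisfying (a) or (b). This implies the first estimate in \eqref{eq:sharp}.

Suppose not. For each $j$, choose a flow and a maximum point of $Q$ with $\Lambda=j$ and $Q\ge jL^2+j^3$. Then $\log(\rho_0H_0)\ge j^3$, so $\mu\le Cj^{-3}$ by Theorem~\ref{thm:main}. Rescale so that $H_0=1$, and take $R_j=\sqrt{\rho_0}$ as before. Along a subsequence the eigenvalues of $\Ah_0$ converge, and from now on $\ell_a$ denotes their limits. Thus $\ell_1=0$, $\ell_a\ge0$ and $\sum_a\ell_a=1$. Put
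\[
 q=\sum_a\ell_a^2\in[1/n,1],\qquad h(s)=(1+2qs)^{-1/2}.
\]
Fix $\tau>0$; constants may now depend on $\tau$. Let $\bar H=2\sqrt{1+2\tau}$, and let $\sigma$ be the first time at which $s=\tau$, or $|X|=R_j/2$, or $H\notin(1/\bar H,\bar H)$. Up to time $\sigma$ we have $C^{-1}\le Z\le C$ and $|Y|\le Cj$. In particular $\delta Y^2\to0$ uniformly, and $W\ge0$.

\step{The curvature along the path.}
By \eqref{eq:identity},
\begin{equation}\label{eq:longbounds}
 \E|\Ah_\sigma-\Ah_0|^2\le C/j,\qquad \E[W_{11}(s\wedge\sigma)]\le C\mu^2 .
\end{equation}
Under the measure $Z_\sigma\,d\Pb$, the stopped process $\Ah$ is a bounded martingale with quadratic variation $2\int|\nabla\Ah|^2ds$. Hence $\sup_{s\le\sigma}|\Ah-\Ah_0|$ and $\int_0^\sigma|\nabla\Ah|^2ds$ tend to zero in probability. We next show that
\begin{equation}\label{eq:gradH}
 \int_0^\sigma|\nabla H|^2ds\to0\quad\text{in probability.}
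\end{equation}

In an eigenframe of $A$, the Codazzi equation gives, for $b\ne c$ and without summation,
\[
 \kh_b\nabla_cH=H(\nabla_b\Ah_{cb}-\nabla_c\Ah_{bb}).
\]
Therefore $\kh_{n-1}|\nabla H|\le CH|\nabla\Ah|$. This proves \eqref{eq:gradH} if at least two of the $\ell_a$ are positive, which by \eqref{eq:L} always happens in case (a).

In the remaining case (b) holds. A subsequence then converges smoothly to a convex noncollapsed ancient flow whose second fundamental form has rank one at the base point. By Hamilton's strong maximum principle \cite{Hamilton86}, the limit is the product of $\R^{n-1}$ and a flow of curves. These curves must be round circles. So $\nabla H\to0$ locally uniformly. Since $\sup_{s\le\sigma}|X|$ is bounded in $L^2$, we obtain \eqref{eq:gradH} again.

Now $dH=\nabla_aH\,d\beta^a-|\Ah|^2H^3ds$ and $h'=-qh^3$. It follows that, uniformly in probability,
\[
 H\to h,\qquad A\to h\operatorname{diag}(\ell_a),\qquad Z\to1 .
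\]
In particular $\Pb(\sigma=\tau)\to1$, and Proposition~\ref{prop:endpoint} applies with $\bar\kappa_a=\ell_ah$. Recall that $\theta=\mu^2/\gamma$, and note that $\int_0^\tau qh^2=\frac12\log(1+2q\tau)$. Averaging \eqref{eq:identity} over the stopping times $s\wedge\sigma$ gives
\begin{equation}\label{eq:upper}
 \limsup_{j\to\infty}\ \frac2{\tau\mu^2}\int_{\tau/2}^\tau\E[ZW_{11};s\le\sigma]\,ds\le\frac1{2\gamma}\log(1+2q\tau).
\end{equation}

\step{The linearized system.}
Consider \eqref{eq:linear} with $\varkappa=\mu$. We have $W=\Ah+\mu(1+o(1))g$ and $|WE_1|^2\le CW_{11}$. By \eqref{eq:longbounds}, $\xi$ is bounded in $L^2$ uniformly in $s$, and $\xi_1\to-h$ in $L^1$. By Gronwall's inequality, $y$, $\eta$ and $w$ are bounded in $L^2$ as well.

Multiply these processes by $1_{\{s\le\sigma\}}$ and pass to weak limits in $L^2(ds\times d\Pb)$, keeping the same letters. The coefficients converge boundedly in measure, and stochastic integration is weakly continuous. So the limits solve \eqref{eq:linear} with $A=h\operatorname{diag}(\ell_a)$ and $w_1=-h$. Consequently $J=y/h+\beta^1$ is a martingale with
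\begin{equation}\label{eq:J}
 dJ=h^{-1}\sum_{b\ge2}w_b\,d\beta^b .
\end{equation}

The variable $y(\tau)$ is the weak limit of $\mu^{-1}\langle e_1,\nu\rangle(x_\tau)1_{\{\sigma=\tau\}}$. By Proposition~\ref{prop:endpoint}, $J_\tau$ is $\cG$-measurable. We can thus expand $J_\tau=\sum_k\Phi_k\,\mathcal H_k(\tau)$, where the $\Phi_k$ depend only on $\beta^\perp$, and the $\mathcal H_k$ are the Hermite martingales defined by $\mathcal H_0=1$ and $\mathcal H_k=k\int\mathcal H_{k-1}\,d\beta^1$. Let $\Phi_k(s)$ be the conditional expectation of $\Phi_k$ at time $s$. The coefficient of $d\beta^1$ in $dJ$ is $\sum_kk\,\Phi_k(s)\mathcal H_{k-1}(s)$, and it vanishes by \eqref{eq:J}. By orthogonality, $\Phi_k=0$ for $k\ge1$. Hence $J$, and with it $w_2,\dots,w_n$, depend only on $\beta^\perp$.

Fix $b\ge2$. Inserting $y=h(J-\beta^1)$ into the equation for $\eta_b$ gives
\[
 \xi_b(s)=w_b(s)-\ell_bh(s)\eta_b(s)=-\ell_b^2h(s)\int_0^sh^2\beta^1\,d\beta^b+(\text{a functional of }\beta^\perp).
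\]
The two terms are orthogonal, since the first is odd in $\beta^1$. So, for almost every $s$,
\begin{equation}\label{eq:xi}
 \E[\xi_b(s)^2]\ge\ell_b^4\,h(s)^2\int_0^s4r\,h(r)^4\,dr
 \ge\frac{\ell_b^4\,h(s)^2}{q^2}\big(\log(1+2qs)-1\big).
\end{equation}

\step{The lower bound.}
Let $v_2,\dots,v_n$ be bounded measurable processes. Before taking the limit, evaluate $W\ge0$ on the vector $E_1-\mu\sum_{b\ge2}v_bE_b$. This gives
\[
 \frac{W_{11}}{\mu^2}\ge\frac2H\sum_{b\ge2}v_b\xi_b-\sum_{b,c\ge2}W_{bc}v_bv_c .
\]
Multiply by $Z1_{\{s\le\sigma\}}$, integrate, and let $j\to\infty$, using $W\to\operatorname{diag}(\ell_a)$. Taking the supremum over $v$, we see that the left side of \eqref{eq:upper} is at least
\[
 \frac2\tau\int_{\tau/2}^\tau\sum_{\ell_b>0}\frac{\E[\xi_b^2]}{\ell_bh^2}\,ds .
\]
By the Cauchy--Schwarz inequality, $\sum_b\ell_b^3\ge q^2$. For large $\tau$, \eqref{eq:xi} and \eqref{eq:upper} therefore give
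\[
 \log(1+q\tau)-1\le\frac1{2\gamma}\log(1+2q\tau).
\]
Since $\gamma>1/2$, this fails as $\tau\to\infty$. The claim is proved.

\step{The cylindrical constant.}
Fix $\gamma'>1/2$ and $\gamma>m\gamma'/(n-m)$. We now know that $-\kh_1\le\gamma'/\log(\rho H)$ wherever $\rho H$ is large. Take $U=\Ah-g/(n-m)$ and $\Lambda=1$, and suppose that $Q\to\infty$ along a sequence of maximum points. Then $\mu\to0$ by \eqref{eq:cylindrical}, so $\delta=\mu/\gamma\to0$. The bound \eqref{eq:cylgap} holds as before and contradicts Proposition~\ref{prop:key}. Thus $Q$ is bounded above. Choosing $\gamma'$ close to $1/2$ and $(n-m)\gamma$ close to $m/2$ gives the second estimate in \eqref{eq:sharp}.
\end{proof}

The example uses an auxiliary function of the kind introduced by Friedman--McLeod \cite{FM85} for semilinear heat equations.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $k=n-m$, fix $c\in(0,k)$, and put $\phi(v)=c/\log(1/v)$, so that $\phi'=\phi^2/(cv)$. Write points of $\R^{n+1}$ as $(\mathbf x,\mathbf y)\in\R^m\times\R^{k+1}$, and let $x=|\mathbf x|$. For $0<d\le1$ consider the closed embedded hypersurface
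\[
 f:=|\mathbf y|^2-\frac{x^2}{2m}+x^4-d^2=0 .
\]
Since $D^2f\ge\operatorname{diag}(-\frac1mI_m,2I_{k+1})$, eigenvalue interlacing gives $|Df|\kappa_1\ge-1/m$ and $|Df|\kappa_{m+1}\ge2$. Also $|Df||A|\le C(n)$. So \eqref{eq:cone} holds with $\alpha$ independent of $d$, and it is preserved by the flow.

\step{The neck pinches.}
Fix a small $x_0>0$. Over $\{x\le x_0\}$ the flow is initially a graph $|\mathbf y|=r(x,t)$, which solves
\[
 r_t=\frac{r_{xx}}{1+r_x^2}+(m-1)\frac{r_x}x-\frac kr .
\]
As $d\to0$, the initial hypersurfaces converge smoothly away from the origin. By pseudolocality \cite[Theorem~1.5]{INS19} and interior estimates \cite{EH91}, the curvature and its derivatives stay uniformly bounded outside $B_{x_0/2}$, for a time independent of $d$, as long as the flow exists.

During this time, the maximum principle for $r_x$ shows that $r_x\ge0$ on $[0,x_0]$, and that $r_x$ is bounded while $r(0,t)$ is bounded away from zero. The flow thus stays smooth and graphical until $r(0,t)\to0$. At $x=0$ we have $-r_t=H\ge\alpha/r$. So for small $d$ the first singular time is some $T\le d^2/(2\alpha)$, and $r(0,t)\to0$ as $t\to T$.

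\step{A lower bound for the profile.}
Let $v=r^2/2$, $G=v_x/x$ and $N=G-\phi(v)$. Initially $G=\frac1{2m}-2x^2$, and $v$ decreases in time. Choose $x_0$ and then $d$ so small that
\[
 2\phi(v)<c,\qquad \frac{k-m\phi(v)}c>1+\phi(v)\qquad\text{on }[0,x_0]\times[0,T),
\]
and that $N>0$ for $t=0$ and for $x=x_0$. The last condition can be arranged because $T\to0$ as $d\to0$. We claim that $N>0$ throughout.

With $z=r_x^2=x^2G^2/(2v)$, we have
\[
 v_t=\frac{G+x^2\phi'G+xN_x-z}{1+z}+(m-1)G-k,\qquad N_t=\frac1x\partial_xv_t-\phi'v_t .
\]
At a first zero of $N$ we have $N_x=0$, $N_{xx}\ge0$ and $N_t\le0$. The terms involving derivatives of $N$ contribute $N_{xx}/(1+z)$ to $N_t$ if $x>0$, and $(m+2)N_{xx}$ if $x=0$. Hence $N_t\ge x^{-1}\partial_x\cF-\phi'\cF$, where
\[
 \cF=\frac{\phi-(1-2\phi/c)z}{1+z}+(m-1)\phi-k,
\]
and the derivative is computed with $z=x^2\phi^2/(2v)$ and $v_x=x\phi$.

As a function of $(\phi,z)$, the quantity $\cF$ increases in $\phi$, and satisfies $-(1+\phi)\le\partial_z\cF\le0$ and $\cF\le m\phi-k$. Also $x^{-1}\partial_xz\le\phi^2/v$, since $\phi^2/v$ decreases in $v$. Therefore
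\[
 N_t\ge\frac{\phi^2}v\Big(\frac{k-m\phi}c-1-\phi\Big)>0,
\]
a contradiction. This proves the claim.

At $x=0$ we have $\kappa_1=\dots=\kappa_m=-G/r$ and $\kappa_{m+1}=\dots=\kappa_n=1/r$. Thus $k\kappa_n-H=-m\kappa_1$ and $\alpha/r\le H\le k/r$. Consequently
\[
 -\frac{\kappa_1}H\ge\frac{\phi(v)}k=\frac{c}{k\,(2\log H+O(1))}\qquad\text{as }t\to T .
\]
Taking $c$ close to $k$ completes the proof.
\end{proof}

\end{document}
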